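\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Quasi-isometries of the Basilica Thompson group]{Quasi-isometries of the Basilica Thompson group induce homeomorphisms of the Basilica}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every quasi-isometry of the Basilica Thompson group induces a homeomorphism of the Basilica Julia set, and every finitely generated group quasi-isometric to it acts on the Basilica with locally finite kernel. We prove this for a two-parameter family of virtually simple rearrangement groups that includes the groups of all the rabbits. No two members of the family are quasi-isometric.
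\end{abstract}

\maketitle

\section*{Introduction}

The Basilica Thompson group $T_B$ of Belk and Forrest \cite{BF15} is a finitely generated, virtually simple group of homeomorphisms of the Julia set of $z^2-1$. Witzel and Zaremsky \cite{WZ} proved that it is not finitely presented. We show that the fractal can be recovered from the large-scale geometry of this group.

We work with a family of rearrangement groups $G_{d,n}$ of fractals $J_{d,n}$, where $d,n\ge 2$ (Definition~\ref{def:groups}). The space $J_{d,n}$ is a tree of circles that meet $n$ at a time, at points called \emph{junctions}, and the circles are subdivided $d$-adically. We have $G_{2,2}=T_B$. The $G_{2,n}$ are the groups of the rabbits \cite{BF19}, that is, of the Julia sets from the bulbs attached to the main cardioid of the Mandelbrot set. Fix a junction $o$.

\begin{theorem*}
Let $d,n,d',n'\ge 2$.
\begin{enumerate}
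\item Every quasi-isometry $f$ of $G_{d,n}$ induces a homeomorphism $\alpha$ of $J_{d,n}$. For each junction $q$, it maps $\{x\mid xo=q\}$ into a uniformly bounded neighborhood of $\{y\mid yo=\alpha(q)\}$.
\item If $G_{d,n}$ and $G_{d',n'}$ are quasi-isometric, then $(d,n)=(d',n')$.
\item Every finitely generated group quasi-isometric to $G_{d,n}$ acts on $J_{d,n}$ with locally finite kernel. For each $k$, it has finitely many orbits of sets of $k$ junctions lying on a common circle.
\end{enumerate}
\end{theorem*}

In particular, a finitely generated simple group quasi-isometric to $T_B$ is itself a group of homeomorphisms of the Basilica. The topology of $J_{d,n}$ depends only on $n$, so by (2) the geometry of the group detects more than the topology of the fractal.

Witzel and Zaremsky proposed rearrangement groups as a source of infinitely many quasi-isometry classes of simple groups, to be separated by finiteness properties. They set the rabbits aside, expecting their groups not to be finitely presented either. Since every $G_{d,n}$ is virtually simple, (2) shows that the rabbits give such a family all the same. Finitely presented families are due to Caprace and R\'emy \cite{CR} and to Skipper, Witzel and Zaremsky \cite{SWZ}. Those results separate groups by invariants without describing their quasi-isometries. We know of no earlier theorem like (1) or (3) for a virtually simple relative of Thompson's groups.

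The proof has two parts. First we show that a quasi-isometry of the group induces a quasi-isometry of the tree of circles. This is analogous to the preservation of the lamplighter's position in the work of Eskin, Fisher and Whyte \cite{EFW} and of Genevois and Tessera \cite{GT}, although our lamps are infinite. It exploits the fact behind \cite{WZ}, that distant parts of the fractal cannot be modified at the same time. A quasi-isometry of this tree carries little information, since all the trees in question are quasi-isometric. In the second part we show that the induced map also preserves the images of pointwise limits of group elements, and that these determine the fractal. Using a preserved pattern in this way goes back to Schwartz \cite{Sch}.

The first part has no evident analogue for Thompson's groups themselves, and the following is left open.

\begin{question*}
Does every quasi-isometry of Thompson's group $T$ induce a homeomorphism of the circle?
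\end{question*}

\section{Background}

We define the groups, describe them through their actions on trees, and record two facts from geometry and topology. The description by local actions follows the pattern of Burger--Mozes groups and of Le Boudec's variants \cite{LB}. Duchesne and Tarocchi \cite{DT} describe the full homeomorphism groups of the rabbits in this way.

\subsection{The groups}

We use the terminology of \cite{BF19}, which is summarized in \cite[Section~1]{WZ}.

\begin{definition}[The groups $G_{d,n}$]\label{def:groups}
The base graph has one vertex $o$ and $n$ loops. The replacement rule turns a directed edge into a directed path of $d$ edges, with $n-1$ numbered loops attached at each interior vertex. We write $J=J_{d,n}$ for the limit space and $G=G_{d,n}$ for the rearrangement group.
\end{definition}

An \emph{expansion} is a graph obtained from the base graph by finitely many replacements. Each of its edges determines a \emph{cell} of $J$. An element of $G$ is given by an isomorphism of directed graphs between two expansions, and it maps corresponding cells by the \emph{canonical} homeomorphisms. For $d=n=2$, one replacement produces the base graph used in \cite{WZ}, so $G_{2,2}=T_B$.

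Let $D=\Z[1/d]/\Z\subseteq\R/\Z$. A \emph{standard arc} is the image of an interval $[i/d^k,(i+1)/d^k]$ with $k\ge0$. A \emph{subdivision with $m$ carets} is obtained from $[0,1]$ by cutting a standard arc into $d$ equal parts $m$ times. The Higman--Thompson group $T_d$ consists of the orientation preserving homeomorphisms of $\R/\Z$ that map the arcs of one subdivision affinely to those of another. It is transitive on $D$, and $F_d$ denotes the stabilizer of $0$. We use two known results.
\begin{itemize}
\item The group $T_d$ is finitely generated and simple \cite[Section~4]{Bro}, where it is called $T_{d,1}$.
\item An element of $F_d$ given by subdivisions with $m$ carets has word length $O(m)$ in $F_d$ \cite{BCS}.
\end{itemize}
The number of carets needed is subadditive, so an element of $T_d$ of word length $k$ needs only $O(k)$ carets.

\subsection{The tree of circles}

Each loop in an expansion determines a \emph{circle} in $J$, which the repeated subdivision of the loop parametrizes by $\R/\Z$. The vertices of expansions are the \emph{junctions}. Each junction lies on $n$ circles, and the junctions on a circle are the points with parameter in $D$. The incidence graph of circles and junctions is a tree $\cT$. Removing the interior of an edge leaves two \emph{half-trees}.

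At each vertex $v$ of $\cT$ we label the neighbors by a bijection $\lambda_v$. If $v$ is a circle, $\lambda_v$ is the parameter in $D$. If $v\ne o$ is a junction, the circle on which it was created has label $0$, and the others have their numbers $1,\dots,n-1$. The circles at $o$ are labeled $0,\dots,n-1$ arbitrarily. Let $c_0$ be the one with label $0$, and let $e_0$ be the edge $\{o,c_0\}$. The edge labeled $0$ at $v$ is either $e_0$ or leads towards $e_0$. We write $\cT_v$ for the half-tree that is bounded by this edge and contains $v$.

The \emph{local action} of an automorphism $g$ of $\cT$ at $v$ is $\sigma(g,v)=\lambda_{gv}\,g\,\lambda_v^{-1}$. It satisfies
\begin{equation}\label{eq:cocycle}
\sigma(gh,v)=\sigma(g,hv)\,\sigma(h,v).
\end{equation}
Call $v$ \emph{singular} for $g$ if $\sigma(g,v)\ne 1$. The automorphisms fixing $e_0$ correspond bijectively to the families of local actions that fix the label $0$.

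\begin{lemma}[Tree model]
The group $G$ acts faithfully on $\cT$. Its image consists of the automorphisms that have finitely many singular vertices and whose local actions at circles lie in $T_d$.
\end{lemma}

\begin{proof}
A cell consists of a standard arc of a circle and everything attached at the interior junctions of that arc. A canonical homeomorphism is affine on the arc and preserves all labels in the attached parts. So rearrangements act as described. The action is faithful because junctions are dense in $J$.

Conversely, let $g$ be such an automorphism. Choose a finite set of circles with connected union that contains the singular circles and all circles through $o$, through $g^{-1}o$, or through a singular junction. Subdivide these circles so that their common points are subdivision points and $g$ maps the pieces affinely to standard arcs. Add a loop for each remaining circle through a subdivision point. The result is an expansion, so is its image under $g$, and $g$ is canonical on each cell.
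\end{proof}

From now on, primes indicate the objects belonging to a second pair $(d',n')$.

\begin{lemma}[Homeomorphisms]\label{lem:homeo}
An isomorphism $\alpha\colon\cT\to\cT'$ that preserves or reverses the cyclic order of the junctions on each circle is induced by a unique homeomorphism $J\to J'$.
\end{lemma}

\begin{proof}
For a circle $c$, let $r_c\colon J\to c$ collapse everything attached at a junction of $c$ to that junction. These retractions are continuous and separate points, so they embed the compact space $J$ in the product of its circles. For a junction $q$, the point $r_c(q)$ is the neighbor of $c$ in the direction of $q$ in $\cT$. On each circle, $\alpha$ extends to a homeomorphism $c\to\alpha(c)$. The product of these homeomorphisms sends each junction $q$ to $\alpha(q)$. By density it maps $J$ onto $J'$, and the resulting homeomorphism is unique.
\end{proof}

\subsection{Generators and simplicity}

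We identify $T_d$ with the group of elements that fix $c_0$ and are singular at most there. Likewise $\Sym(n)$ is the group of elements that fix $o$ and are singular at most there. Let $R_o$ and $R_c$ be the subgroups of $G$ supported in $\cT_o$ and in $\cT_{c_0}$. They commute and intersect trivially, and $F_d\le R_c$.

\begin{lemma}[Generators]
The group $G$ is generated by $T_d$ and $\Sym(n)$, and it is transitive on the edges of $\cT$.
\end{lemma}

\begin{proof}
Let $H=\langle T_d,\Sym(n)\rangle$. If $v\notin e_0$, then some element of $T_d$ or $\Sym(n)$ moves $v$ closer to $e_0$ and has no singular vertex in $\cT_v$. By induction, an element of $H$ maps $\cT_v$ onto $\cT_o$ or $\cT_{c_0}$ preserving labels. So $H$ is transitive on edges. By conjugation, it also contains every element of $G$ that fixes $e_0$ and is singular only at $v$. Given $g\in G$ fixing $e_0$, we can multiply on the right by such an element to remove a singular vertex farthest from $e_0$ without creating others. Hence $g\in H$.
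\end{proof}

\begin{proposition}[Virtual simplicity]
The normal closure $M$ of $T_d$ in $G$ is simple and has finite index.
\end{proposition}

\begin{proof}
The quotient $G/M$ is generated by the image of $\Sym(n)$, so it is finite. For simplicity we use the standard double commutator argument. Let $N$ be a non-trivial normal subgroup of $M$. Some element of $N$ moves some half-tree $A_0$ off itself. Let $A$ be any half-tree. Choose disjoint half-trees $A_1\subseteq A_0$ and $A_2\subseteq\cT\setminus A$, and choose $h\in G$ mapping the half-tree opposite $A_2$ into $A_1$. All positive powers of $h$ map $A$ into $A_0$, and one of them lies in $M$. Hence some $g\in N$ moves $A$ off itself.

If $a,b\in M$ are supported in $A$, then $[a,b]=[[a,g],b]\in N$. Taking $A=x\cT_{c_0}$ shows that $N$ meets the simple group $xT_dx^{-1}$ non-trivially, for every $x\in G$. So $N=M$.
\end{proof}

\subsection{Trees and planes}

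A map $f$ is a \emph{$K$-quasi-isometric embedding} if
\[
K^{-1}\dist(x,y)-K\le\dist(fx,fy)\le K\dist(x,y)+K,
\]
and a \emph{$K$-quasi-isometry} if in addition its image is $K$-dense. A quasi-geodesic in a tree stays near a geodesic. Hence a quasi-isometry $\beta$ of trees induces a bijection $\partial\beta$ of ends, and it maps the center of three ends close to the center of their images. The bounds depend only on the constants of $\beta$.

\begin{lemma}[Lines in trees]\label{lem:lines}
Let $(u_k)_{k\in\Z}$ be vertices of a tree with $\dist(u_k,u_{k+1})\le L$. Suppose that $\dist(u_k,u_l)\le 2L+1$ implies $|k-l|\le R$. Then $|k-l|\le R(\dist(u_k,u_l)+1)$ for all $k,l$.
\end{lemma}

\begin{proof}
Each vertex of the geodesic $[u_k,u_l]$ is within distance $L$ of some $u_m$. The indices belonging to adjacent vertices differ by at most $R$.
\end{proof}

Since the plane is unicoherent, a closed subset of $\R^2$ that separates two points $p,p'$ contains a closed connected subset that separates them \cite[\S57]{Kur}. We call the latter a \emph{separator}.

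\begin{lemma}[Order of separators]\label{lem:order}
Let $\Sigma_1,\Sigma_2$ be disjoint separators of $p$ and $p'$. Then all paths from $p$ to $p'$ meet the same one of them first.
\end{lemma}

\begin{proof}
Otherwise each lies in the component of $p$ in the complement of the other. Follow a path from $p'$ to $p$ until it first meets one of them, say $\Sigma_1$. This shows that $p'$ lies in the component of $p$ in $\R^2\setminus\Sigma_2$, a contradiction.
\end{proof}

\section{Proof}

Fix a finite symmetric generating set $S_T\not\ni1$ of $T_d$ that contains the non-trivial rotations by multiples of $1/d$. Give $G$ the word metric for $S=S_T\cup(\Sym(n)\setminus\{1\})$. The \emph{position} of $x\in G$ is $\pi x=xo$. The map $\pi\colon G\to\cT$ is $2$-Lipschitz, and we also write $\pi$ for the corresponding map on $G'$. All constants may depend on $G$ and $G'$.

The \emph{pivot} of a step from $x$ to $xs$ in the Cayley graph is $xc_0$ if $s\in S_T$, and $xo$ otherwise. It is an endpoint of both $xe_0$ and $xse_0$. By \eqref{eq:cocycle},
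\begin{equation}\label{eq:pivot}
\sigma((xs)^{-1},v)=\sigma(x^{-1},v)\quad\text{unless $v$ is the pivot.}
\end{equation}

Our first goal is to show that quasi-isometries respect positions. The basic tool says that paths working on opposite sides of an edge cannot run parallel for long.

\begin{lemma}[Deleting steps]\label{lem:delete}
\leavevmode
\begin{enumerate}
\item Every $h\in G$ fixing $e_0$ is a product $h_oh_c$ with $h_o\in R_o$, $h_c\in R_c$ and $|h_o|,|h_c|\le|h|$.
\item Let $A$ be a half-tree. Suppose that $x,y$ are joined by a path with all pivots in $A$, and that $x',y'$ are joined by a path with no pivot in $A$. Then
\[
\dist(x,y)\le\dist(x,x')+\dist(y,y').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be an edge of $\cT$. Let $A_o$ and $A_c$ be the half-trees it bounds, containing its junction and its circle respectively. Consider a path whose first and last vertices map $e_0$ to $e$, and cut it at all vertices with this property.

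The two steps at a vertex $z$ have their pivots in $ze_0$. So within each piece, all pivots lie on one side of $e$. Suppose a piece runs from $z$ to $z'$ and has its pivots in $A_o$. Then $z^{-1}$ and $z'^{-1}$ agree on $e$, and by \eqref{eq:pivot} they have the same local actions throughout $A_c$. Hence they agree on $A_c$, so $z^{-1}z'\in R_o$. Symmetrically, the other pieces spell elements of $R_c$. Thus the letters with pivot in $A_o$ spell an element of $R_o$, the remaining letters spell an element of $R_c$, and the whole word spells their product. Applied to a geodesic from $1$ to $h$, this gives (1).

For (2), let $e$ bound $A$. We claim that in any closed path, the letters with pivot in $A$ spell $1$. If some vertex of the path maps $e_0$ to $e$, start there and use $R_o\cap R_c=1$. Otherwise either all pivots lie in $A$ or none do. Now form a closed path from the two given paths and from geodesics joining $x$ to $x'$ and $y'$ to $y$. By the claim, $x^{-1}y$ is spelled by some of the letters of the two geodesics.
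\end{proof}

\begin{lemma}[Factorization]\label{lem:factor}
There is a constant $C$ with the following property. If $\dist(o,go)\le M$, then $g$ is a product of at most $5(M+1)$ elements of $S\cup R_o\cup R_c$, each of length at most $C|g|$.
\end{lemma}

\begin{proof}
As $z$ runs along a geodesic from $1$ to $g$, the edge $ze_0$ visits every edge between $e_0$ and $ge_0$. Cutting at first visits writes $g$ as a product of at most $M+1$ elements of length at most $|g|$, each fixing $o$ or $c_0$. So it suffices to write an element $g$ fixing $o$ or $c_0$ as a product of five suitable elements.

If $g$ fixes $o$, then $g=sh$ with $s\in\Sym(n)$ and $h$ fixing $e_0$, and Lemma~\ref{lem:delete}(1) applies. If $g$ fixes $c_0$, let $t=\sigma(g,c_0)$. By \eqref{eq:cocycle}, $t$ is a product of at most $|g|$ elements of $S_T$. The element $t^{-1}g$ fixes $e_0$ and has length at most $2|g|$, so it accounts for two factors.

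If $t\in F_d$ we are done. Otherwise represent $t$ by subdivisions with $m=O(|g|)$ carets, and say the range subdivision has $i$ arcs between $0$ and $t(0)$. Choose $j\in\{1,\dots,d-1\}$ congruent to $i$ modulo $d-1$. There is a subdivision with $m$ carets that has $i$ arcs between $0$ and $j/d$. Let $a\in F_d$ map it to the range subdivision of $t$, and let $r\in S_T$ be the rotation by $j/d$. Then $t=arb$ with $b\in F_d$. Both $a$ and $b$ need at most $m$ carets, so they have length $O(|g|)$.
\end{proof}

\begin{lemma}[Planes move slowly]\label{lem:plane}
For all $K$ and $\varepsilon>0$ there is a constant $C$ such that every $K$-quasi-isometric embedding $\varphi\colon\Z^2\to G$ satisfies
\[
\dist\bigl(\pi\varphi(0,0),\pi\varphi(\rho,\rho)\bigr)\le\varepsilon\rho+C\quad\text{for all integers }\rho\ge1 .
\]
\end{lemma}

\begin{proof}
Extend $\varphi$ to $\R^2$ by rounding coordinates down. Extend $\pi\varphi|_{\Z^2}$ to a continuous map $\psi\colon\R^2\to\cT$ that sends each unit square into the convex hull of the images of its corners. There is an integer $L$, depending only on $K$, such that for $|z-z'|\le1$ all pivots of a geodesic from $\varphi(z)$ to $\varphi(z')$ are at distance less than $L$ from $\psi(z)$. Consequently, if $\psi$ is constant equal to $w$ on a connected set containing $a$ and $b$, then $\varphi(a)$ and $\varphi(b)$ are joined by a path with pivots in the open $L$-ball around $w$.

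Put $p=(0,0)$, $p'=(\rho,\rho)$ and $\ell=\dist(\psi p,\psi p')$. Choose $m\ge\ell/(2L)-2$ interior vertices $w_1,\dots,w_m$ of $[\psi p,\psi p']$ at mutual distances at least $2L$. Each $\psi^{-1}(w_i)$ contains a separator $\Sigma_i$ of $p$ and $p'$. The boundary of $[0,\rho]^2$ consists of two paths from $p$ to $p'$. Let $a_i$ and $b_i$ be the points where these first meet $\Sigma_i$. By Lemma~\ref{lem:order} we can renumber so that both the $a_i$ and the $b_i$ occur in order. Then
\[
\sum_{i<m}\bigl(|a_i-a_{i+1}|+|b_i-b_{i+1}|\bigr)\le4\rho .
\]

Let $\delta=\varepsilon/(2L)$. If $m-1\le\delta\rho$, then $\ell\le\varepsilon\rho+6L$. Otherwise at least half of the summands are at most $8/\delta$. Let $i$ index such a summand. The open $L$-balls around $w_i$ and $w_{i+1}$ are disjoint, so an edge separates their vertex sets. Lemma~\ref{lem:delete}(2) gives
\[
\dist(\varphi a_i,\varphi b_i)\le\dist(\varphi a_i,\varphi a_{i+1})+\dist(\varphi b_i,\varphi b_{i+1}).
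\]
Hence $|a_i-b_i|$ is bounded in terms of $K$ and $\varepsilon$. This puts $a_i$ within bounded distance of $p$ or $p'$, and so $w_i$ is within bounded distance of an endpoint of $[\psi p,\psi p']$. Only boundedly many $i$ have this property. Therefore $m$, and with it $\ell$, is bounded in terms of $K$ and $\varepsilon$.
\end{proof}

\begin{lemma}[Sublinear error]\label{lem:sublinear}
For all $K$, $M$ and $\varepsilon>0$ there is a constant $C$ such that every $K$-quasi-isometric embedding $f\colon G\to G'$ satisfies
\[
\dist(\pi fx,\pi fy)\le\varepsilon\dist(x,y)+C\quad\text{whenever}\quad\dist(\pi x,\pi y)\le M .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:factor} we may assume that $y=xh$ with $h\in R_o\cup R_c$.

Take elements of $F_d$ supported in $[0,1/d]$ and in $[1-1/d,1]$, with non-trivial slope at $0$ and at $1$ respectively. They generate a copy of $\Z^2$ in $R_c$. It is undistorted in $G$, because the logarithms of the slopes of $\sigma(g,c_0)$ are $O(|g|)$. A conjugate of it lies in $R_o$. So $h$ commutes with one of two fixed undistorted copies of $\Z^2$. Let $z$ be the element $(1,1)$ of that copy.

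Choose $\rho=C_1(|h|+1)$, where $C_1$ depends only on $K$, so large that
\begin{equation}\label{eq:far}
\dist\bigl(f(x),f(xz^\rho)\bigr)>2(K|h|+K)\ge\dist\bigl(f(x),f(y)\bigr)+\dist\bigl(f(xz^\rho),f(yz^\rho)\bigr).
\end{equation}
The second inequality holds because $yz^\rho=xz^\rho h$. Join the points $f(xz^j)$, $0\le j\le\rho$, by geodesics. Given $\eta>0$, Lemma~\ref{lem:plane} shows that all pivots of this path are within $\eta\rho+C_2$ of $\pi fx$, where $C_2$ depends only on $K$ and $\eta$. The same holds with $y$ in place of $x$. By \eqref{eq:far} and Lemma~\ref{lem:delete}(2), no edge separates the two sets of pivots. So $\dist(\pi fx,\pi fy)\le2\eta\rho+2C_2$. Take $\eta=\varepsilon/(2C_1)$.
\end{proof}

So far $f$ only had to be an embedding. We now use a quasi-inverse to improve the sublinear error to a bounded one.

\begin{proposition}[Positions are preserved]\label{prop:position}
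Let $f\colon G\to G'$ be a $K$-quasi-isometry. There is a quasi-isometry $\beta\colon\cT\to\cT'$ with $\dist(\beta\pi x,\pi fx)\le C$ for all $x\in G$. Both $C$ and the constants of $\beta$ depend only on $K$.
\end{proposition}

\begin{proof}
We first bound $\dist(\pi f(x),\pi f(xh))$ for $x\in G$ and $h\in R_o$. The case $h\in R_c$ is symmetric. Fix hyperbolic elements $\gamma_1,\gamma_2,\gamma_3\in G$ with distinct attracting ends in $\partial\cT_{c_0}$. They exist because $G$ is edge-transitive and $\cT_{c_0}$ contains infinitely many disjoint half-trees.

For $i\ne j$, put $g_k=\gamma_i^k$ and $g_{-k}=\gamma_j^k$ for $k\ge0$. Then $(\pi(xg_k))_{k\in\Z}$ is a quasi-geodesic in $\cT$ with constants independent of $x$. The sequence $u_k=\pi f(xg_k)$ has steps of length at most some $L$ depending only on $K$. Suppose that $\dist(u_k,u_l)\le2L+1$. Lemma~\ref{lem:sublinear}, applied to a quasi-inverse of $f$, gives
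\[
\dist\bigl(\pi(xg_k),\pi(xg_l)\bigr)\le\varepsilon|k-l|+C(K,\varepsilon)
\]
for every $\varepsilon>0$. For small $\varepsilon$ this bounds $|k-l|$. By Lemma~\ref{lem:lines}, $(u_k)$ is a quasi-geodesic with constants depending only on $K$. Hence the three sequences $(\pi f(x\gamma_i^k))_{k\ge0}$ converge to distinct ends $\xi_i(x)$, and $\pi f(x)$ is uniformly close to the center of these ends.

Since $h$ fixes $\cT_{c_0}$ pointwise, $x\gamma_i^k$ and $xh\gamma_i^k$ have the same position for large $k$. Their distance is at most $|h|+2k|\gamma_i|$. By Lemma~\ref{lem:sublinear}, the positions of their images are at distance $o(k)$. Quasi-geodesic rays with distinct ends diverge linearly, so $\xi_i(x)=\xi_i(xh)$ for all $i$. Thus $\pi f(x)$ and $\pi f(xh)$ are close to the same center, with a bound independent of $x$ and $h$.

By Lemma~\ref{lem:factor}, $\dist(\pi fx,\pi fy)$ is therefore bounded by an affine function of $\dist(\pi x,\pi y)$. For each vertex $v$ choose $x_v$ with $v\in x_ve_0$, and set $\beta(v)=\pi f(x_v)$. This map is coarsely Lipschitz, and $\beta\pi$ is close to $\pi f$. The same construction applied to a quasi-inverse of $f$ gives a coarse inverse of $\beta$.
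\end{proof}

We turn to the second part of the proof, in which $\beta$ is replaced by an isomorphism. Sending $d$ to $1$ defines a ring homomorphism $\Z[1/d]\to\Z/(d-1)$, the \emph{residue}. The \emph{color} of a point of $D$ is the residue of its representative in $[0,1)$. There are $d-1$ colors, and each is dense in the circle. For $a\ne b$ we write $(a,b)$ and $[a,b]$ for the positively oriented arcs from $a$ to $b$.

\begin{definition}[Rich sets and full subtrees]
A set $R\subseteq D$ is \emph{rich} if it has at least two points and, for all distinct $a,b\in R$, the set $R\cap(a,b)$ contains every color. A non-empty subtree $U\subseteq\cT$ is \emph{full} if it contains all $n$ neighbors of each of its junctions and a rich set of neighbors of each of its circles. We then also call its set of ends $\partial U$ \emph{full}.
\end{definition}

Removing a point from a rich set leaves a rich set. A full subtree has no leaves, so it is the convex hull of its ends. Given a circle $c$ and a set $R$ of its junctions, let $U(c,R)$ be the subtree spanned by $c$ and the components of $\cT\setminus\{c\}$ that meet $R$. It is full if and only if $R$ is rich.

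Below, pointwise convergence refers to the discrete topology.

\begin{lemma}[Limits of group elements]\label{lem:limits}
The full subtrees are exactly the images of those maps $\cT\to\cT$ that are pointwise limits of sequences in $G$.
\end{lemma}

\begin{proof}
The residue of the length of an arc with endpoints in $D$ is the number of pieces, modulo $d-1$, in any partition of it into standard arcs. So $T_d$ preserves these residues. Conversely, arcs with equal residues have such partitions with equally many pieces. Hence the pointwise limits of $T_d$ are exactly the injections $\tau\colon D\to D$ that preserve the cyclic order and the residues of arcs.

On an arc avoiding $a$ and $0$, the residue of $[a,z]$ differs from the color of $z$ by a constant. It follows that $\tau(D)$ is rich. It also follows that if $R$ is rich and $a\in R$, then $R\setminus\{a\}$ is a dense linear order without endpoints in which each residue of $[a,z]$ occurs densely. The back-and-forth argument then gives such a $\tau$ with $\tau(0)=a$ and $\tau(D)=R$. In particular $T_d$ preserves richness, and the image of a pointwise limit of $G$ is full.

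Conversely, let $U$ be full. After translating, assume that $e_0\subseteq U$. Build an isomorphism $\iota\colon\cT\to U$ outwards from $\iota(e_0)=e_0$. Use the identity on labels at junctions, and at each circle use a map $\tau$ as above that fixes $0$ and has the required image. Given a finite subtree $Y\supseteq e_0$, replace the map $\tau$ at each circle of $Y$ by an element of $F_d$ that agrees with it on the neighbors in $Y$. Use the identity at all other vertices. This defines an element of $G$ that agrees with $\iota$ on $Y$.
\end{proof}

\begin{proposition}[Full sets are preserved]\label{prop:full}
For $f$ and $\beta$ as in Proposition~\ref{prop:position}, both $\partial\beta$ and its inverse map full sets to full sets.
\end{proposition}

\begin{proof}
Let $x_k\to\iota$ pointwise, and put $y_k=f(x_k)$. The maps $g\mapsto y_k^{-1}f(x_kg)$ are $K$-quasi-isometries sending $1$ to $1$. Since balls in $G$ and $G'$ are finite, we may assume that they converge pointwise to a $K$-quasi-isometry $f_\infty$. For each $g\in G$ and all large $k$,
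\begin{equation}\label{eq:limit}
\dist\bigl(y_k\,\pi f_\infty(g),\ \beta\iota(go)\bigr)=\dist\bigl(\pi f(x_kg),\ \beta\pi(x_kg)\bigr)\le C .
\end{equation}
The vertices $\pi f_\infty(g)$ are $(2K+1)$-dense in $\cT'$. So for every vertex $w$, the sequence $y_kw$ eventually stays within $C'=C+2K+1$ of some fixed vertex $z(w)$.

Choose $w_1,w_2$ at distance more than $C'$ from $w$, with $w\in[w_1,w_2]$. Then $y_kw$ eventually lies on the finite segment $[z(w_1),z(w_2)]$. By a diagonal argument, a subsequence of $(y_k)$ converges pointwise to a map $\iota'$. By \eqref{eq:limit}, $\beta(\iota\cT)$ is at finite Hausdorff distance from $\iota'\cT'$. So $\partial\beta$ maps $\partial(\iota\cT)$ onto $\partial(\iota'\cT')$, and Lemma~\ref{lem:limits} applies. For the inverse, use a quasi-inverse of $f$.
\end{proof}

It remains to reconstruct the fractal from the full sets. The \emph{branches} at a junction $q$ are the sets of ends of the $n$ components of $\cT\setminus\{q\}$. Call a non-empty set $Z\subseteq\partial\cT$ \emph{stable} if its intersection with every full set is empty or full. Stable sets are full, because $\partial\cT$ is.

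\begin{lemma}[Recognizing junctions]\label{lem:junctions}
Branches are stable. If $\partial\cT$ is partitioned into $k\ge2$ stable sets, then $k\ge n$. If $k=n$, these sets are the branches at a junction.
\end{lemma}

\begin{proof}
When a full subtree is intersected with a component of $\cT\setminus\{q\}$, the only neighbor that a remaining vertex can lose is $q$. So branches are stable.

Next we show that if $\partial U_1$ and $\partial U_2$ are disjoint and stable, then the full subtrees $U_1$ and $U_2$ are disjoint. Suppose not. The tree $U_1\cap U_2$ contains no ray, so it has a vertex of valence at most $1$. Its junctions have valence $n$, so this vertex is a circle $c$. Let $A_i$ be the set of neighbors of $c$ in $U_i$. Then $|A_1\cap A_2|\le1$, and hence $A_2\setminus A_1$ is rich.

Choose distinct $a,b\in A_1$, named so that $(b,a)$ contains two points $p,p'$ of $A_2\setminus A_1$, in this order. The set
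\[
R=\bigl(A_1\cap[a,b]\bigr)\cup\bigl((A_2\setminus A_1)\cap(p,p')\bigr)
\]
is rich. Indeed, any open arc between two of its points contains an open subarc of $[a,b]$ with endpoints in $A_1$, or one of $[p,p']$ with endpoints in $A_2\setminus A_1$. The tree $U_1\cap U(c,R)$ has no leaves, and in it $c$ has the set of neighbors $A_1\cap[a,b]$, which is not rich. So $\partial U_1\cap\partial U(c,R)$ is neither empty nor full, a contradiction.

Now let $\partial U_1,\dots,\partial U_k$ be a partition into stable sets. Some edge leaves $U_1$, and it must lead from a circle of $U_1$ to a junction $q$. No $U_j$ contains $q$, since it would then contain that circle. So each $\partial U_j$ lies in one of the $n$ branches at $q$, and the claims follow.
\end{proof}

\begin{lemma}[Recognizing circles]\label{lem:circles}
Let $\phi\colon D\to D'$ be a bijection such that $R$ is rich if and only if $\phi(R)$ is. Then $\phi$ preserves or reverses the cyclic order, and $d=d'$.
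\end{lemma}

\begin{proof}
Let $a\ne b$ be points of a set $A$. Suppose that $A\setminus\{a\}$ and $A\setminus\{b\}$ are rich but $A$ is not. Then some open arc between two points of $A$ lacks a color in $A$, and the endpoints of any such arc must be $a$ and $b$. This arc contains no point of $A$, since otherwise a shorter arc would lack the same color.

The set $A=D\cap[a,b]$ satisfies the hypothesis, and therefore so does its image. Hence $\phi$ maps $D\cap(a,b)$ into one of the two arcs between $\phi(a)$ and $\phi(b)$. The same holds for $D\cap(b,a)$, and by surjectivity the two arcs are different. So $\phi$ preserves separation of pairs, which means that it preserves or reverses the cyclic order.

Call a subset of $D$ \emph{unavoidable} if it meets every rich set. The colors give $d-1$ disjoint unavoidable sets. Now take any finite partition of $D$. A finite union of nowhere dense sets is nowhere dense. So, shrinking an open arc once for each color, we find a proper open arc $I$ and for each color a part whose points of that color are dense in $I$. Together these points of $I$ form a rich set that meets at most $d-1$ parts. Thus $d-1$ is the largest number of pairwise disjoint unavoidable sets, and $d=d'$.
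\end{proof}

We can now prove parts (1) and (2) of the main theorem, in a uniform form.

\begin{theorem}\label{thm:main}
Let $f\colon G_{d,n}\to G_{d',n'}$ be a $K$-quasi-isometry. Then $(d,n)=(d',n')$, and there is a unique automorphism $\alpha$ of $\cT$ such that $\dist(\alpha(xo),f(x)o)$ is bounded for $x\in G$. It is induced by a homeomorphism of $J$. Moreover, there is a finite set $\Phi$ of junctions, depending only on $K$, such that
\begin{equation}\label{eq:finite}
\alpha(xo)\in f(x)\Phi\quad\text{for all }x\in G.
\end{equation}
\end{theorem}

\begin{proof}
Let $\beta$ be given by Proposition~\ref{prop:position}. By Proposition~\ref{prop:full}, $\partial\beta$ and its inverse preserve stable sets. Lemma~\ref{lem:junctions}, applied in both directions, gives $n=n'$. It also gives a bijection $\alpha$ of junctions such that $\partial\beta$ maps the branches at $q$ to the branches at $\alpha(q)$.

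Let $B$ be a branch at $q$. A junction $p\ne q$ lies in the corresponding component of $\cT\setminus\{q\}$ if and only if $B\cup B'=\partial\cT$ for some branch $B'$ at $p$. So $\alpha$ preserves whether a junction separates two others. Two junctions lie on a common circle exactly when no junction separates them, and the circles correspond to the maximal sets of junctions that are pairwise so related. Hence $\alpha$ extends to an isomorphism $\cT\to\cT'$. It acts on branches as $\partial\beta$ does, and branches separate ends, so $\partial\alpha=\partial\beta$.

In particular, $\alpha$ and its inverse preserve full subtrees. Applying this to the trees $U(c,R)$ shows that on each circle $\alpha$ satisfies the hypothesis of Lemma~\ref{lem:circles}. So $d=d'$, and Lemma~\ref{lem:homeo} provides the homeomorphism.

Every circle is the center of three ends, so $\alpha$ is uniformly close to $\beta$. Thus $\dist(\alpha(xo),f(x)o)\le C$ for a constant $C$ depending only on $K$. Uniqueness holds because an automorphism of $\cT$ with bounded displacement fixes all ends and is therefore trivial.

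Finally, fix $g_1,g_2\in G$ such that $o$ lies on $[g_1o,g_2o]$ at distance more than $C$ from both endpoints. Then $\alpha(xo)$ lies on $[f(xg_1)o,f(xg_2)o]$. The elements $f(x)^{-1}f(xg_i)$ have length at most $K|g_i|+K$. So $f(x)^{-1}\alpha(xo)$ lies on one of finitely many finite segments, which gives \eqref{eq:finite}.
\end{proof}

By uniqueness, $\alpha$ is unchanged when $f$ is changed by a bounded amount, and it is compatible with composition. We obtain a homomorphism from the quasi-isometry group of $G$ to the homeomorphism group of $J$ that extends the action of $G$. This leads to part (3).

\begin{theorem}
Let $\Gamma$ be a finitely generated group quasi-isometric to $G$. Then $\Gamma$ acts on $J$ by homeomorphisms with locally finite kernel. For each $k$, it has finitely many orbits of sets of $k$ junctions lying on a common circle.
\end{theorem}

\begin{proof}
Let $u\colon\Gamma\to G$ be a quasi-isometry with quasi-inverse $\bar u$. The maps $f_\gamma(x)=u(\gamma\,\bar u(x))$ are $K$-quasi-isometries for a single $K$, and $f_\gamma f_\delta$ is at bounded distance from $f_{\gamma\delta}$. So Theorem~\ref{thm:main} gives an action of $\Gamma$ on $J$ and a finite set $\Phi$ with
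\begin{equation}\label{eq:action}
\gamma(xo)\in f_\gamma(x)\Phi\quad\text{for all }\gamma\in\Gamma,\ x\in G.
\end{equation}

The group $G$ is transitive on circles. By the proof of Lemma~\ref{lem:limits}, $T_d$ has finitely many orbits of $k$-element subsets of $D$. So there is a finite set $B\subseteq G$ such that every set $P$ of $k$ junctions on a circle lies in $xBo$ for some $x\in G$. For $\gamma=\bar u(x)^{-1}$ we have $f_\gamma(x)=u(1)$. By \eqref{eq:action}, $\gamma P$ then lies in a finite set independent of $P$. This proves the statement about orbits.

Let $N$ be a finitely generated subgroup of the kernel. Then $u(N)$ lies in a connected subgraph $Y$ of the Cayley graph that stays within bounded distance of $u(N)$. For each $y\in Y$ there is $\gamma\in N$ such that $f_\gamma(y)$ lies in a fixed ball. For $g\in G$, \eqref{eq:action} gives $ygo=\gamma(ygo)\in f_\gamma(yg)\Phi$, and this lies in a finite set independent of $y$. Hence $Yq$ is finite for every junction $q$.

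Choose an expansion $E_1$ such that every $s\in S$ is canonical on each of its cells, and let $V_1$ be its vertex set. Fix $y_0\in Y$. Choose an expansion $E_2$ whose vertex set contains the finite set $YV_1$ and on whose cells $y_0^{-1}$ is canonical.

Suppose that $y\in Y$ and that $y^{-1}$ is canonical on a cell $X$ of $E_2$. Then $y^{-1}X$ is a cell with no point of $V_1$ in its interior, so it is contained in a cell of $E_1$. Hence $(ys)^{-1}$ is canonical on $X$ for all $s\in S$. As $Y$ is connected, every $y^{-1}$ with $y\in Y$ is given by an isomorphism from $E_2$ to some expansion. Only finitely many expansions have as many edges as $E_2$. So $Y$ is finite, and hence so is $N$.
\end{proof}

\end{document}
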